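\documentclass[a4paper,1p]{elsarticle}
\usepackage{amsmath,amssymb,amsthm,tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dom}[1]{\mathsf{#1}}
\numberwithin{equation}{section}

\begin{document}

\begin{frontmatter}
\title{Proof of the Razumov--Stroganov conjectures on the strip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Razumov--Stroganov correspondence is a theorem for the dense $O(1)$ loop model on the cylinder. We prove its conjectured analogues on the strip. For reflecting boundaries this includes the conjecture on vertically symmetric fully-packed loops, and its counterpart in odd size. For one or two open boundaries we allow arbitrary boundary rates, as proposed by de~Gier and Rittenberg.

The method treats the two colours of a fully-packed loop configuration on an equal footing. On the square and on several of its quotients, and for every loop weight, we show that the black and the white Temperley--Lieb transfer matrices act in the same way on the joint enumeration of the two link patterns. On the square, this identity contains both Wieland's theorem and the original correspondence.
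\end{abstract}
\end{frontmatter}

\section{Introduction}

Alternating sign matrices (ASM) are in bijection with fully-packed loop configurations (FPL), the black and white colourings of the edges of a square grid with two edges of each colour at every vertex and alternating colours on the boundary. The paths of each colour pair up the boundary points of that colour, so an FPL has a black and a white link pattern. Wieland \cite{wie} showed, by means of gyration, that the enumeration of FPL by these two patterns and by the number of closed loops is unchanged when the patterns are rotated in opposite directions.

Razumov and Stroganov \cite{rs1} conjectured that the enumeration by the black pattern alone is the ground state of the periodic dense $O(1)$ loop model. Cantini and Sportiello proved this in \cite{cs1}. In \cite{cs2} they added a spectral parameter, settling a conjecture of Di~Francesco, and treated a family of dihedral domains which includes the half-turn and quarter-turn symmetry classes. Both proofs rely on the rotation of link patterns by gyration.

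A second group of conjectures concerns the loop model on a strip, where there is no rotational symmetry. With reflecting boundaries and even size, the ground state should count vertically symmetric FPL \cite{rs2,prgn}. In odd size it should count FPL on a rectangle with one defect line \cite{prgn,dg}. Mitra, Nienhuis, de~Gier and Batchelor \cite{mngb} proposed versions with one or two open boundaries, and de~Gier and Rittenberg \cite{dgr} refined these by arbitrary boundary rates. The vertical case was singled out for later study in \cite{cs1}, and is described as unsolved in \cite{sp24}, together with its variants for U-turn and off-diagonally symmetric ASM. We know of no later proof.

Here we prove the correspondence for reflecting boundaries in every size (Theorem~\ref{thm.vert}), and for one or two open boundaries with arbitrary rates (Theorem~\ref{thm.wall}). We also strengthen the theorem of \cite{cs1} on the square itself. If $\Phi$ enumerates FPL by both link patterns, with a weight $\tau$ per closed loop, then
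\[
H_b\,\Phi=H_w\,\Phi\qquad\text{for every }\tau ,
\]
where $H_b$ and $H_w$ are the Temperley--Lieb Hamiltonians of the two colours (Theorem~\ref{thm.bw}). At $\tau=1$, summing over the white pattern turns $H_w$ into a scalar, and the Razumov--Stroganov equation remains. The idea of the proof is to draw the black transfer matrix as a line around the domain, to push this line through the lattice, and to find that it comes out white.

The tools are those of integrable lattice models. The two-colour fully-packed loop model with equal loop weights was solved by Dei~Cont and Nienhuis \cite{dn}, and Jacobsen and Zinn-Justin \cite{jz} related it to $U_q(\widehat{sl}_4)$. Our crossing is the $R$-matrix of that algebra written in terms of loops. The reflection equation and the double-row construction are used as in Sklyanin \cite{skl}, and the U-turn and diagonal boundaries are those of Kuperberg \cite{kup}. Cantini and Sportiello have studied the joint enumeration on U-turn domains \cite{sp24}. They have also announced work towards a black and white correspondence, involving FPL with cuts and loop models on finite cylinders \cite{sp25}; we have not been able to compare its precise statement with Theorem~\ref{thm.bw}.

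Section~\ref{sec.stat} defines the domains and states the theorems. Section~\ref{sec.proof} deduces them from a short list of local relations, which are verified in Section~\ref{sec.local}. Section~\ref{sec.persp} mentions what is left open.

\section{Statement of the results}\label{sec.stat}

\subsection{Fully-packed loops}

A domain is a portion of the square lattice together with its external edges. An FPL colours every edge black or white, with two edges of each colour at each vertex of degree four. Some consecutive sides of the domain are \emph{alternating}: the colours of their external edges are fixed and alternate, also around the corners. External edges on the other sides are called \emph{legs}. In each domain below, the alternating sides carry $L\ge2$ black edges. We number them $1,\dots,L$ clockwise from the bottom of the left side, and number the white ones in the same way.

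The first four domains have $L=2n$ points of each colour.
\begin{description}
\item[$\dom S_L$] is the $n\times n$ square, with four alternating sides.
\item[$\dom U_L$] has width $2n$ and height $n$. Its left, top and right sides alternate, starting with white. The bottom legs are joined in consecutive pairs, each pair forming one edge called a U-turn. A black U-turn has weight $\omega$.
\item[$\dom{UU}_L$] is the $L\times L$ square with alternating left and top sides. It has U-turns along the bottom and right sides, with weights $\omega$ and $\omega'$ respectively when black.
\item[$\dom O_L$] is the part of the $L\times L$ square lying weakly above its rising diagonal. The left and top sides alternate. A vertex on the diagonal keeps only its left and upper edges, which must have the same colour. These FPL encode off-diagonally symmetric ASM.
\end{description}
In the remaining domains a black path may end on a leg. We then say that it ends on the \emph{wall}.
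\begin{description}
\item[$\dom V_L$] has width $2\lceil L/2\rceil-1$ and height $\lfloor L/2\rfloor$. Its left, top and right sides alternate, starting and ending with black. For even $L$ all legs are white, and we obtain the vertically symmetric FPL of size $L+1$. For odd $L$ exactly one leg, in any position, is black \cite{dg}.
\item[$\dom M_L$] is the $L\times L$ square. Its left and top sides alternate, starting with black. The bottom legs are white and the right legs are black. We obtain the vertically and horizontally symmetric FPL of size $2L+3$ \cite{dgr}. A configuration has weight $\beta^{\lfloor m'/2\rfloor}$.
\item[$\dom W_L$] has width $L+1$ and height $L$. Its left and top sides alternate, starting and ending with white. All legs are black, except that the rightmost bottom leg is white when $L$ is even. A configuration has weight $\alpha^{\lfloor m/2\rfloor}\beta^{\lfloor m'/2\rfloor}$.
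\end{description}
Here $m$ counts the vertices of the bottom row whose two vertical edges are black, and $m'$ counts the vertices of the last column whose two horizontal edges are black.

\subsection{Temperley--Lieb operators}

A \emph{link pattern} is a non-crossing matching of $1,\dots,L$. In the presence of a wall some points may be unmatched, provided they lie under no arc, and we regard them as attached to the wall.

The operator $e_i$ joins $i$ to $i+1$ and joins their former partners to each other. If $i$ and $i+1$ were already joined, it multiplies the pattern by $\tau$. Walls occur only at $\tau=1$, and a line from wall to wall is erased. The operator $f_1$ attaches the point $1$ and its partner to the wall, and $f_L$ does the same for the point $L$. We set
\[
H=\sum_{i=1}^{L-1}e_i ,\qquad H^{\rm per}=H+e_L ,
\]
where in $H^{\rm per}$ the operator $e_L$ acts on the points $L$ and $1$.

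Let $\Psi(\Lambda)$ be the formal sum of the black link patterns of all FPL on $\Lambda$, with the weights given above. For the first four domains we also set
\[
\Phi(\Lambda)=\sum_{\phi}\operatorname{weight}(\phi)\;\tau^{\ell(\phi)}\;\pi_b(\phi)\otimes\pi_w(\phi),
\]
where $\pi_b,\pi_w$ are the two link patterns and $\ell$ is the total number of closed loops. Subscripts $b$ and $w$ indicate on which factor an operator acts.

\subsection{The theorems}

\begin{theorem}[Reflecting boundaries]\label{thm.vert}
Let $\tau=1$. For every $L$,
\[
H\,\Psi(\dom V_L)=(L-1)\,\Psi(\dom V_L).
\]
For even $L$ the same equation holds on $\dom U_L$, $\dom{UU}_L$ and $\dom O_L$.
\end{theorem}

\begin{theorem}[Open boundaries]\label{thm.wall}
Let $\tau=1$. For every $L$ and all $\alpha,\beta$,
\begin{align*}
(H+\beta f_L)\,\Psi(\dom M_L)&=(L-1+\beta)\,\Psi(\dom M_L),\\
(H+\alpha f_1+\beta f_L)\,\Psi(\dom W_L)&=(L-1+\alpha+\beta)\,\Psi(\dom W_L).
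\end{align*}
\end{theorem}

Theorem~\ref{thm.vert} contains Conjecture~3 of \cite{rs2} and the odd case of \cite{prgn,dg}. Theorem~\ref{thm.wall} gives the refined correspondences of \cite{dgr}. (The two-boundary domains are specified there by drawings; $\dom W_L$ has the dimensions, and the parities of $m$ and $m'$, stated in that paper.) For $\alpha,\beta\ge0$ each equation determines its solution up to a factor. Indeed it is the stationarity equation of a Markov chain in which $e_1e_3e_5\cdots$ sends all states to a single one.

\begin{theorem}[Black and white]\label{thm.bw}
For every $\tau$,
\begin{align*}
H^{\rm per}_b\,\Phi(\dom S_L)&=H^{\rm per}_w\,\Phi(\dom S_L),\\
H_b\,\Phi(\Lambda)&=H_w\,\Phi(\Lambda)\qquad\text{for }\Lambda=\dom U_L,\ \dom{UU}_L,\ \dom O_L .
\end{align*}
More generally, these identities hold with the Hamiltonians replaced by the transfer matrices $T(a)$ and $D(a)$ of Section~\ref{ssec.rows}, respectively.
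\end{theorem}

For example, let $\pi=(12)(34)$ and $\pi'=(14)(23)$, so that $H\pi=2\tau\pi+\pi'$ and $H\pi'=2\pi+\tau\pi'$. Direct enumeration, with $\omega=0$, gives
\[
\Phi(\dom U_4)=\tau\,\pi\otimes\pi+\pi\otimes\pi'+\pi'\otimes\pi,\qquad
\Phi(\dom O_4)=2\,\pi\otimes\pi+\pi'\otimes\pi' ,
\]
and both vectors are annihilated by $H_b-H_w$.

\section{Proof of the theorems}\label{sec.proof}

\subsection{Diagrams and local relations}

All the statements are polynomial in $\tau$, so we may take $0<\lambda<\pi/2$ and put
\[
[u]=\frac{\sin\lambda u}{\sin\lambda},\qquad \tau=[2].
\]
We shall often use $[u+1]+[u-1]=\tau[u]$ and $[u+v][u-v]=[u]^2-[v]^2$. Angles are measured in right angles, and the \emph{slope} of a line is its angle with the horizontal.

A \emph{pattern} on marked points of the boundary of a disk gives each point a colour and matches the points of each colour without crossings. Arcs of different colours may cross. A \emph{diagram} is a plane graph with a linear combination of patterns at each node. To evaluate it, choose a pattern at each node so that colours agree along the edges, multiply the coefficients, concatenate the arcs, replace each closed loop by $\tau$, and sum over all choices. A subdiagram can be replaced by any other of the same value. A lattice vertex carries the sum of the six patterns with one arc of each colour. Thus $\Phi(\Lambda)$ is the value of $\Lambda$, with the colours fixed on its alternating sides.

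We need one more node, the \emph{crossing} $X(u)$ of two oriented lines. Its half-edges can be paired in three ways. In a \emph{turn}, each incoming half-edge is joined to the outgoing half-edge of the other line. In a \emph{cap}, the two incoming half-edges are joined, and so are the two outgoing ones. In a \emph{pass}, both lines go straight. The coefficients are
\begin{equation}\label{eq.X}
\begin{array}{l|ccc}
&\text{turn}&\text{cap}&\text{pass}\\\hline
\text{arcs of the same colour}&[1-u]&[u]&0\\
\text{arcs of different colours}&1&0&[u]
\end{array}
\end{equation}
This node is invariant under reflections, and under the reversal of both lines. It conserves the number of black half-edges from input to output. The parameter $u$ will always be the angle between the directions of the two lines.

When lines are drawn from left to right, we give them the sign $+$ if they are oriented rightwards and $-$ otherwise. A crossing is then an operator on two adjacent lines. If $\theta$ is the slope of the rising line minus that of the falling line, this operator is $R^+(\theta)=X(\theta)$ for equal signs and $R^-(\theta)=X(2-\theta)$ for opposite signs. We put
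\[
G=\tau^{-1}R^-(0).
\]
It exchanges two lines of opposite directions.

For a fixed parameter $\xi$, a line of sign $\epsilon$ and slope $-a$ is reflected on a horizontal boundary into a line of slope $a$ by the operator $K^\epsilon(a)$, which preserves the colour and has weights
\begin{equation}\label{eq.K}
[\xi-\epsilon a]\ \text{ on black},\qquad [\xi+\epsilon a]\ \text{ on white}.
\end{equation}

Divide the lattice vertices into sources and sinks in chessboard fashion, and orient the edges accordingly. A \emph{strand} is an additional oriented line with a fixed direction, neither horizontal nor vertical. We draw it along any staircase of the dual lattice that is monotone in the same sense as that direction. Its crossings are given the angles of the fixed direction, with the following convention:
\begin{quote}
\emph{a crossing of a strand with a lattice edge at an obtuse angle $u$ is divided by $[u]$.}
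\end{quote}

\begin{proposition}[Local relations]\label{prop.local}
\leavevmode
\begin{enumerate}
\item[\rm(a)] A strand can be moved across a lattice vertex.
\item[\rm(b)] A line can be moved across the crossing of two other lines, whatever their orientations. This crossing may be $G$.
\item[\rm(c)] $G^2=1$, and $G$ turns a black arc into a white arc and conversely.
\item[\rm(d)] With the reflections acting on the lower of two lines, and $R=R^{\epsilon\epsilon'}$,
\[
K^\epsilon(a)\,R(a+a')\,K^{\epsilon'}(a')\,R(a'-a)
=R(a'-a)\,K^{\epsilon'}(a')\,R(a+a')\,K^\epsilon(a).
\]
\item[\rm(e)] The operators $R^\pm(\theta)$ on two given lines all commute.
\end{enumerate}
\end{proposition}

The proof is in Section~\ref{sec.local}. The convention on obtuse angles matters only in (a), since the other moves have the same angles on both sides. Below we take $0<a<1$, and then extend the resulting identities analytically.

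\subsection{Strands along the boundary}\label{ssec.rows}

Choose the chessboard so that the black edges of the left side point inwards. The two external edges at a corner between alternating sides have opposite colours, and both point in or both point out. Hence on vertical alternating sides black points in and white points out, while on horizontal ones black points out and white points in.

A \emph{tile} is a crossing resolved into its two non-crossing pairings, all of one colour. A \emph{row} is a sequence of tiles along the boundary, with a chosen direction. In each tile the outer end is joined to the part of the row lying ahead with weight $[1-a]$, and to the part lying behind with weight $[a]$. Replacing $a$ by $1-a$ reverses the direction.

\begin{lemma}\label{lem.side}
Let a strand run along an alternating side, with the colours of the external edges fixed outside the strand.
\begin{enumerate}
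\item[\rm(i)] Following its orientation, the strand can change only from white to black along a vertical side, and only from black to white along a horizontal side.
\item[\rm(ii)] Suppose that it has constant colour, and meets the edges of that colour at the angle $a$ on a vertical side, or $1-a$ on a horizontal side. Then every edge has the same colour on both sides of the strand, and the strand acts as a row on the points of its own colour only. This row is directed along the strand if it is black, and against it if it is white.
\end{enumerate}
\end{lemma}

\begin{proof}
The colour changes only at a two-coloured turn. There, the outer colour of an inward edge is the new colour of the strand, and the outer colour of an outward edge is its old colour. This gives (i).

In (ii), an edge of the other colour is crossed by a pass at an obtuse angle, so with weight $1$. At an edge of the same colour, the pairing of weight $[1-a]$ is the turn on a vertical side and the cap on a horizontal side. By the orientations just listed, it joins the outer end to the outgoing half of a black strand, and to the incoming half of a white one.
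\end{proof}

In particular, a strand that meets vertical sides before horizontal ones, and is black at both ends, is black throughout. The same holds for white, with horizontal sides first. When a side is followed twice, we apply the lemma to the outer passage first.

The periodic transfer matrix $T(a)$ is a closed row directed counter-clockwise. Its value $T(0)$ is a rotation by one step. Changing a single tile inserts an operator $e_i$, so
\begin{equation}\label{eq.T}
T(a)=T(0)\bigl([1-a]^L+[a]\,H^{\rm per}\bigr)+O(a^2).
\end{equation}

The double-row transfer matrix $D(a)$ consists of an outer row directed towards the point $1$ and an inner row directed towards $L$, joined by an arc at each end. We allow operators $\kappa$ and $\kappa'$ on these arcs, equal to $1$ unless stated otherwise. With $\rho_i(a)=[1-a]+[a]e_i$,
\[
D(a)=\tr\bigl(\kappa'\,\rho_L(a)\cdots\rho_1(a)\,\kappa\,\rho_1(a)\cdots\rho_L(a)\bigr).
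\]
Here $\tr$ closes up an auxiliary line in position $L+1$, on which $\kappa'$ acts, and $\kappa$ acts in position $1$. If $\kappa(0)$ is a scalar, expanding the product gives
\begin{equation}\label{eq.D}
D(a)=[1-a]^{2L}\,\tr\kappa'(a)\;\kappa(a)
+2[a]\,\kappa(0)\bigl(\kappa'_L(0)+\tr\kappa'(0)\;H\bigr)+O(a^2),
\end{equation}
where $\kappa'_L$ is $\kappa'$ acting on the point $L$, and $\tr1=\tau$.

\begin{lemma}\label{lem.cross}
Let the two rows cross once, through the tile $\rho(2a-1)$, with the outer row directed away from the crossing on both sides of it. The resulting operator equals $[2a]\,D(a)$, and also $[2a]$ times the mirror image of $D(a)$.
\end{lemma}

\begin{proof}
At any point, the two rows contribute the tiles $\rho(a)$ and $\rho(1-a)$. The Yang--Baxter equation for $\rho$ therefore moves the crossing past that point and exchanges the rows. At either end the crossing meets an arc and gives the factor $[2-2a]+\tau[2a-1]=[2a]$.
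\end{proof}

\subsection{Proof of the black and white identity}\label{ssec.bw}

In each domain we draw the black transfer matrix with strands, as in Figure~\ref{fig.routes}, and deform it into the white one. By \eqref{eq.T} and \eqref{eq.D}, the identities for the Hamiltonians then follow at first order in $a$. On the square, the order zero gives $T_b(0)\Phi=T_w(0)\Phi$, which is Wieland's theorem and allows us to cancel the rotations at first order.

\begin{figure}[t]
\centering
\begin{tikzpicture}[scale=.68,>=stealth]
\begin{scope}
\fill[gray!25] (0,0) rectangle (2,2);
\draw (-.3,-.3) rectangle (2.3,2.3);
\draw[->] (-.3,1.2)--(-.3,.9); \draw[->] (2.3,.9)--(2.3,1.2);
\fill (-.3,2.3) circle (.09); \fill (2.3,-.3) circle (.09);
\node at (-.65,.5) {$A$}; \node at (2.65,1.6) {$B$};
\node at (1,1) {$\dom S$};
\end{scope}
\begin{scope}[xshift=4.1cm]
\fill[gray!25] (0,0) rectangle (2,2);
\draw[very thick] (-.8,-.3)--(2.3,-.3)--(2.3,2.8);
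\draw (-.6,2.6)--(-.6,0)--(-.45,-.3)--(-.3,0)--(-.3,2.3)--(2,2.3)--(2.3,2.45)--(2,2.6)--cycle;
\draw[->] (-.6,1.2)--(-.6,.9); \draw[->] (1.1,2.6)--(.8,2.6);
\fill (-.6,2.6) circle (.09);
\node at (1,1) {$\dom{UU}$};
\end{scope}
\begin{scope}[xshift=8.2cm]
\fill[gray!25] (0,0) rectangle (3,1.5);
\draw[very thick] (-.8,-.3)--(3.8,-.3);
\draw (-.6,2.1)--(-.6,0)--(-.45,-.3)--(-.3,0)--(-.3,1.65)--(.15,2.1)--(3.6,2.1);
\draw (3.6,2.1)--(3.6,0)--(3.45,-.3)--(3.3,0)--(3.3,1.8)--(.15,1.8)--(-.15,2.1)--(-.6,2.1);
\draw[->] (-.6,1.1)--(-.6,.8); \draw[->] (1.4,2.1)--(1.7,2.1);
\draw[->] (3.6,1.1)--(3.6,.8); \draw[->] (1.7,1.8)--(1.4,1.8);
\fill (-.6,2.1) circle (.09); \fill (3.6,2.1) circle (.09);
\node at (2.2,2.45) {$A$}; \node at (3.95,1.4) {$B$};
\node at (1.5,.75) {$\dom U$};
\end{scope}
\begin{scope}[xshift=13.7cm]
\fill[gray!25] (0,0)--(0,2)--(2,2)--cycle;
\draw[very thick] (0,0)--(2,2);
\draw (-.45,-.3)--(-.6,0)--(-.6,2.6)--(2,2.6)--(2.3,2.45)--(2,2.3)--(-.3,2.3)--(-.3,0)--cycle;
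\draw[->] (-.6,.9)--(-.6,1.2); \draw[->] (-.3,.9)--(-.3,1.2);
\fill (-.45,-.3) circle (.09); \fill (2.3,2.45) circle (.09);
\node at (.6,1.4) {$\dom O$};
\end{scope}
\end{tikzpicture}
\caption{The strands that produce the black transfer matrix. Dots are black arcs joining two strand ends. The external edges, which the strands cross, are not drawn.}
\label{fig.routes}
\end{figure}

\paragraph{The square}
On any rectangle, let $A$ be a strand of slope $-a$ from the top left corner to the bottom right corner, and let $B$ be a strand of the opposite direction.

\begin{lemma}[Exchange]\label{lem.exch}
Let $A$ follow the left and bottom sides, and $B$ the right and top sides. Join their ends by a black arc at the top left, and by any combination $C$ of patterns at the bottom right. The value is unchanged if we exchange the two routes, make the arc white, and replace $C$ by $GC$.
\end{lemma}

\begin{proof}
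Move $B$ across all the vertices by (a), so that it runs next to $A$. By (c), the black arc is $G$ applied to a white arc. Slide $G$ to the other end by (b). This exchanges the strands, and $A$ can now be moved across all the vertices.
\end{proof}

On $\dom S_L$ take a black arc for $C$. In the first diagram each strand meets a vertical side and then a horizontal one. By Lemma~\ref{lem.side} both are black, and the value is $T_b(a)\Phi$. In the second diagram both arcs are white and each strand meets a horizontal side first. The strands are therefore white. They run clockwise, so the value is $T_w(a)\Phi$.

\paragraph{Two sides of U-turns}
Up to a scalar, a U-turn on the bottom side is a reflection $K^\pm(1)$, and a suitable choice of $\xi$ gives the weight $\omega$. By (d) with $a'=1$, the reflection point of a strand can slide past a U-turn. The same holds on the right side, with a second parameter $\xi'$, the angle $1-a$ in place of $a$, and the sign $+$ for upward motion.

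On $\dom{UU}_L$ take one strand with three branches, whose ends are joined by a black arc at the top left. It descends the left side with slope $-a$ and is reflected. It then follows the left and top sides, in an inner layer, with slope $a$. After a reflection on the right boundary, it returns along the top. By Lemma~\ref{lem.side} it is black, and the value is $[\xi-a][\xi'-1+a]\,D_b(a)\Phi$.

Move the middle branch across the lattice, and slide both reflections to the bottom right corner. We reach the diagram of Lemma~\ref{lem.exch}, where $C$ is an arc carrying the two reflections. By \eqref{eq.K}, exchanging the colours in $K^+$ gives $K^-$. Hence $GC$ is the same arc travelled backwards. Apply the lemma, slide the reflections back, and return the middle branch to the top and left sides. We obtain the initial diagram with the strand reversed and a white arc. Its value is $[\xi-a][\xi'-1+a]\,D_w(a)\Phi$.

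\paragraph{One side of U-turns}
On $\dom U_L$, consider a strand of sign $\epsilon$ that falls from the top left corner with slope $-a$, is reflected by $K^\epsilon(a)$, and rises to the top right corner. In its \emph{left position} it follows the left side twice and then the top. In its \emph{right position} it follows the top and then the right side twice. We can pass from the right position to the left one in three steps: move the falling branch across the lattice by (a), slide the reflection leftwards by (d), and move the rising branch across the lattice.

Put a strand $A$ of sign $+$ in the left position, and a strand $B$ of sign $-$ in the right position. Let them cross once, through $R^-(2a)$, near the top left corner, so that $A$ is the outer strand along the top. Join their ends by black arcs at both top corners.

By Lemma~\ref{lem.side}, both passages along each vertical side are black, and so is the passage of $A$ along the top. Three half-edges of $R^-(2a)$ are then black, hence so is the fourth, and the passage of $B$ along the top is black too. On black lines $R^-(2a)$ is $\rho(2a-1)$. By Lemma~\ref{lem.cross}, the value is
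\[
[\xi-a][\xi+a][2a]\,D_b(a)\Phi .
\]

Now move $B$ to the left position, inside $A$. Write the arc at the top right as $G$ applied to a white arc, and slide $G$ leftwards along the top. Push $R^-(2a)$, and then $G$, down across the edges of the left side by (b). Next to the boundary we find the left-hand side of (d) with $a'=a$. Replace it by the right-hand side and push both crossings up again. Now $G$ meets the arc at the top left and makes it white. Finally move $A$, which has become the inner strand, to the right position.

We have obtained the initial diagram with both strands reversed and white arcs. The same use of Lemma~\ref{lem.side}, read against the orientations, shows that the strands are white. The value is $[\xi-a][\xi+a][2a]\,D_w(a)\Phi$, as required.

\paragraph{The triangle}
On $\dom O_L$, a strand from the bottom left to the top right can be moved until it crosses only the two edges of each diagonal vertex. Turn the picture so that the diagonal is horizontal. These two crossings then form a product $R^\eta(\theta)R^{-\eta}(\theta')$ with $\theta+\theta'=1$. Reversing the strand, and reflecting its slope in the diagonal, gives $R^{-\eta}(\theta')R^\eta(\theta)$, which is equal by (e). In the original frame, a strand of direction $\theta\in(0,1)$ can therefore be replaced by one of direction $3-\theta$.

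Take an outer strand of direction $a$ and an inner one of direction $1-a$, both along the left and top sides, joined by black arcs at both ends. By Lemmas~\ref{lem.side} and~\ref{lem.cross} the value is $D_b(a)\Phi$. Replace the inner direction by $2+a$. The strands are now opposite, so we can exchange them by sliding $G$ from one arc to the other, and both arcs become white. Replace the new inner direction $a$ by $3-a$. Both strands now meet the top side first, and the value is $D_w(a)\Phi$.

This completes the proof of Theorem~\ref{thm.bw}. \qed

\subsection{Proof of the vertical conjecture}

Set $\tau=1$. Each $e_i$ then preserves the sum of the coefficients of a vector. Summing Theorem~\ref{thm.bw} over the white pattern gives the theorem of \cite{cs1} on $\dom S_L$, and Theorem~\ref{thm.vert} on $\dom U_L$, $\dom{UU}_L$ and $\dom O_L$.

In $\dom U_L$ with $\omega=0$, the bottom left vertex has white left and lower edges. Its other two edges are black, and by induction the whole first column is frozen. Deleting this column leaves $\dom V_L$ and preserves the black pattern. This proves the theorem for even $L$.

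Let $L=2n-1\ge3$. Take the rectangle of width $2n$ and height $n-1$, with three alternating sides starting with white, and with white U-turns ($\xi=1$). Between the lattice and the U-turns insert an extra line, oriented rightwards, of small slope $\delta$. It crosses the legs of each U-turn through $X(1+\delta)$ and $X(1-\delta)$. Colour its left end black and its right end white, and call the resulting vector $\Phi_\delta$.

The two new ends continue the alternation of both colours and orientations. Strands move across the new crossings by (b), and we normalise their crossings with the extra line as for a lattice edge. The proof given for $\dom U_L$ thus applies. The only change is an additional black point $0$ before the others, and an additional white point $L+1$ after the others. At these points the two tiles have parameters $a\pm\delta$. In Lemma~\ref{lem.cross} we slide the crossing away from the additional point. For black we obtain $D(a)$ with
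\[
\kappa=\rho_0(a+\delta)\,\rho_0(a-\delta)=[1-a]^2-[\delta]^2+[2a]\,e_0 ,
\]
and for white we obtain its mirror image. The identity extends analytically in $a$ and $\delta$. With $r=1-[\delta]^2=[1+\delta][1-\delta]$, formula \eqref{eq.D} gives
\[
(rH+e_0)_b\,\Phi_\delta=(rH+e_L)_w\,\Phi_\delta .
\]
Summing over the white pattern, we find
\begin{equation}\label{eq.odd}
\bigl(r\,(H-L+1)+e_0-1\bigr)\Psi_\delta=0 .
\end{equation}

After this summation an all-white crossing has total weight $[1-u]+[u]=[1+u]$, and $[2\pm\delta]=[1\mp\delta]$. By \eqref{eq.X}, the extra line and one U-turn have the following joint weights.
\[
\begin{array}{l|ccccc}
\text{colours of the line}&b\to b&w\to w&w\to w&b\to w&w\to b\\
\text{legs entering the lattice}&ww&ww&bb&wb&bw\\\hline
\text{weight}&r&r&1&[1+\delta]&[1-\delta]
\end{array}
\]
The line starts black and ends white, so $\Psi_\delta/[1+\delta]$ is a polynomial in $r$ of degree at most $n-1$. Its coefficient of $r^{n-1}$ counts the configurations with exactly one black leg, in an even column, and this leg is joined to the point $0$.

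The restriction to even columns is automatic. The rectangle has as many sources as sinks, so as many black edges enter it as leave it. Since $n$ leave through the top and $n-1$ enter through the vertical sides, a single black leg must point inwards. The first column is again frozen, and deleting it identifies the coefficient of $r^{n-1}$ with $\Psi(\dom V_L)$, the point $0$ playing the role of the wall. The coefficient of $r^n$ in \eqref{eq.odd} now reads $(H-L+1)\Psi(\dom V_L)=0$. \qed

\subsection{Proof of the conjectures with open boundaries}\label{ssec.wall}

We keep $\tau=1$, forget the white connections, and allow black lines to end on the wall. Proposition~\ref{prop.local} remains valid. Put
\[
x=[a],\qquad y=[1-a],\qquad z=[1+a]=[2-a],\qquad d=[2a].
\]
Since $\lambda=\pi/3$, we have
\begin{equation}\label{eq.xyz}
z=x+y,\qquad xz+y^2=1,\qquad d=x(y+z)=z^2-y^2 .
\end{equation}
By polynomiality we may assume $\alpha=g^2$ and $\beta=g'^2$ with $g,g'>0$.

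A vertex with one black leg has exactly one other black edge, either opposite to the leg or along the wall. Delete the line of vertices next to each black wall. For each of its edges along the wall, remember a \emph{bond} $s$, equal to $1$ if the edge was black and $0$ otherwise. The edges that led to the deleted vertices become the new legs. On the bottom wall, a leg is either black, ends on the wall, lies between two bonds $0$ and has weight $g$; or it is white, lies between a bond $0$ and a bond $1$ and has weight $1$. The right wall is described in the same way with $g'$.

The bond at the far end of each wall is $0$, as it comes from a white external edge. At the corner where the walls meet, the bottom and right bonds $(s,s')$ have the following weights:
\begin{equation}\label{eq.corner}
\begin{array}{ll}
1\text{ for }(0,0)&\text{on $\dom W_L$ with $L$ odd},\\
g\text{ for }(0,1),\quad g'\text{ for }(1,0)&\text{on $\dom W_L$ with $L$ even}.
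\end{array}
\end{equation}
These weights reproduce $g\,\Psi(\dom W_L)$. On $\dom M_L$ we delete only the last column, and regard the white bottom side as a wall with $g=0$. Its corner bonds are $(0,0)$, and its leftmost bond is fixed by parity. This reproduces a non-zero multiple of $\Psi(\dom M_L)$.

A strand is now reflected at a bond, and the reflection may change that bond. Call a leg \emph{outward} if it points to the wall. In the order in which the strand travels, a reflection is of \emph{type I} if it precedes an outward leg or follows an inward one, and of \emph{type II} otherwise. Put
\[
c=g^2,\qquad P=1+cxy,\qquad Q=yP+cxd,\qquad N=zP-cyd .
\]
When the bond keeps its value $s$, a black strand continues with weight $p$, or has both halves attached to the wall with weight $f$. A white strand has weight $w$. These weights are
\begin{equation}\label{eq.wallK}
\begin{array}{cc|ccc|c}
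\text{type}&s&p&f&w&t=p+f\\\hline
\mathrm{I}&0&yP&cxd&zP&Q\\
\mathrm{I}&1&y(P-cd)&cyd&N&yP\\
\mathrm{II}&0&z(P-cd)&czd&Q&zP\\
\mathrm{II}&1&zP&-cyd&yP&N
\end{array}
\end{equation}
The strand may also change colour, with weight $gd$, its black half ending on the wall. The bond then changes as follows, again in the order of travel:
\begin{equation}\label{eq.wallchange}
\begin{array}{c|cc}
&b\to w&w\to b\\\hline
\mathrm{I}&0\to1&1\to0\\
\mathrm{II}&1\to0&0\to1
\end{array}
\end{equation}
On the right wall we replace $g$ by $g'$ and $a$ by $1-a$, which exchanges $x$ and $y$. The resulting quantities are denoted by primes.

\begin{proposition}[Wall relations]\label{prop.wall}
\leavevmode
\begin{enumerate}
\item[\rm(a)] A reflection can slide past a leg, up to a factor $z^{\pm1}$.
\item[\rm(b)] At either corner \eqref{eq.corner}, let $C$ be the arc reflected on the bottom wall and then on the right wall, and let $\bar C$ be the arc travelled the other way. Then $GC=\bar C$.
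\end{enumerate}
\end{proposition}

Assuming this, we repeat the deformation used for $\dom{UU}_L$. It remains to evaluate the first and last diagrams, in which the reflections are at the far ends of the walls.

The white edge deleted from the top side pointed into a sink, so the highest leg of the right wall is outward. Similarly, on $\dom W_L$ the leftmost leg of the bottom wall is inward. Both reflections are therefore of type II in the first diagram, and of type I in the last one. The extreme bonds are $0$. So by \eqref{eq.wallchange}, in both diagrams the bottom reflection can only change white to black, and the right reflection only black to white. These are the rules of the adjacent sides in Lemma~\ref{lem.side}. On $\dom M_L$ the bottom reflection is just a scalar, $y$ or $z$, on each colour.

It follows as before that the strand is black in the first diagram and white in the last, and that the bonds are unchanged. The last diagram is a scalar multiple of $\Psi$, because white connections are forgotten. Up to a scalar, the first is $D(a)\Psi$ with
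\[
\kappa=P-cd+cd\,f_1,\qquad \kappa'=P'-c'd'+c'd'f_{L+1},
\]
where $f_{L+1}$ attaches the auxiliary line to the wall. Here $c'=\beta$, while $c=\alpha$ on $\dom W_L$ and $c=0$ on $\dom M_L$. We have $\kappa(0)=1$, $\kappa'_L(0)=1-\beta+\beta f_L$ and $\tr\kappa'(0)=1$. Formula \eqref{eq.D} becomes
\[
D(a)=\text{scalar}+2[a]\,(H+cf_1+\beta f_L)+O(a^2).
\]
Hence $(H+cf_1+\beta f_L)\Psi$ is a multiple of $\Psi$. The coefficients of $\Psi$ are non-negative, and each $e_i$ and $f_i$ preserves their sum. So the multiple is $L-1+c+\beta$, and Theorem~\ref{thm.wall} follows. \qed

\section{Proof of the local relations}\label{sec.local}

\subsection{Crossings and reflections}

The ten patterns on two lines span an algebra with four blocks. One $2\times2$ block acts on the colourings $bw$ and $wb$. A second $2\times2$ block acts on the black arc and the white arc. The two remaining blocks are scalar, and are given by the idempotent $1-e/\tau$ in each colour. From \eqref{eq.X} we read
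\[
\begin{array}{c|ccc}
&bw,\ wb&\text{arcs}&\text{scalar blocks}\\\hline
R^+(\theta)\rule{0pt}{22pt}&\begin{pmatrix}1&[\theta]\\ {}[\theta]&1\end{pmatrix}&[1+\theta]\begin{pmatrix}1&0\\0&1\end{pmatrix}&[1-\theta]\\[12pt]
R^-(\theta)&[2-\theta]\begin{pmatrix}0&1\\1&0\end{pmatrix}&\begin{pmatrix}[\theta]&\tau\\ \tau&[\theta]\end{pmatrix}&[2-\theta]
\end{array}
\]
This proves parts (c) and (e) of Proposition~\ref{prop.local}. It also gives
\begin{equation}\label{eq.inv}
R^-(\theta)R^-(-\theta)=[2-\theta][2+\theta].
\end{equation}

For (d), the reflections are diagonal in each block and all the matrices are symmetric. The two sides of (d) are thus transposes of each other, and we must show that the left side is symmetric. It is diagonal except in one block: the first if $\epsilon=\epsilon'$, and the second otherwise. Write $k_b,k_w$ and $k'_b,k'_w$ for the weights of the two reflections, and put
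\begin{align*}
\Delta_1&=k_bk'_b-k_wk'_w=-[2\xi][\epsilon a+\epsilon'a'],\\
\Delta_2&=k_wk'_b-k_bk'_w=[2\xi][\epsilon a-\epsilon'a'].
\end{align*}
The symmetry condition is $[a'-a]\Delta_1=[a+a']\Delta_2$ if $\epsilon=\epsilon'$, and $[a+a']\Delta_1=[a'-a]\Delta_2$ otherwise. Both hold.

For (b), first let the three lines have equal signs. We need
\[
R^+_1(u)R^+_2(u+v)R^+_1(v)=R^+_2(v)R^+_1(u+v)R^+_2(u).
\]
On three lines of one colour this is the Yang--Baxter equation for $\rho$. If the colours are not all equal, the two lines of the same colour carry a single operator $e$, with eigenvalues $0$ and $\tau$. On its eigenspaces $\rho(\theta)$ equals $[1-\theta]$ and $[1+\theta]$. The equation becomes that of the six-vertex model with weights $([1\mp\theta],[\theta],1)$, which holds for both signs. These two classical equations can be found in \cite{bax}.

Now order the three lines by slope. If the middle line has the same sign as one of the others, the move is a rotation of the one just proved, for arbitrary values of the parameters. In the remaining case the signs are $\pm(+,-,+)$. Multiply the equation on both sides by the inverse \eqref{eq.inv} of the crossing of the first two lines. This gives the equation for the signs $\pm(-,+,+)$, which is already known. The identities are analytic in the slopes, so they also cover $G$.

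\subsection{The lattice vertex}

We prove Proposition~\ref{prop.local}(a). By reversing all orientations if necessary, we may assume that the vertex is a source. On one side of it the strand crosses two edges, at the angles $u=1+v$ and then $v$, where $0<v<1$. On the other side the angles are $2-v$ and then $1-v$. The second diagram is thus the mirror image of the first, with $v$ replaced by $1-v$.

In the first diagram, call the two crossed edges \emph{near} and the other two \emph{far}. Let the strand enter black; the white case is symmetric. We claim that the non-zero terms, after division by $[u]$, are the following. ``Mixed'' stands for either of $bw$ and $wb$, and a pair of edges of equal colour is joined by an arc.
\[
\begin{array}{ccc|l|c}
\text{out}&\text{near}&\text{far}&\text{other black arcs}&\text{weight}\\\hline
b&bb&ww&\text{in--out}&[1-v]\\
b&ww&bb&\text{in--out}&[v]\\
b&\text{mixed}&\text{mixed}&\text{in--near, far--out}&[1-v]\\
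b&\text{mixed}&\text{mixed}&\text{in--far, near--out}&[v]\\
w&\text{mixed}&bb&\text{in--near}&1\\
w&bb&\text{mixed}&\text{in--far}&1
\end{array}
\]
The table is invariant under exchanging near with far and $v$ with $1-v$, so the claim proves (a).

Conservation of colour leaves only the listed colourings. At a one-coloured crossing, the turn and the cap weigh $-[v]$ and $[u]$ at the first edge, and $[1-v]$ and $[v]$ at the second. We compute before dividing by $[u]$, and list the near colours in the order of crossing.
\begin{itemize}
\item In line 1, a cap followed by a turn gives $[u][1-v]$. The other three choices give the other black matching, with total weight $[v]\bigl([u]-[1-v]-\tau[v]\bigr)=0$.
\item In line 2, two passes give $[u][v]$.
\item In lines 3 and 4 with near colours $wb$, a pass followed by a black crossing gives $[u][1-v]$ and $[u][v]$. With near colours $bw$, a black crossing followed by a pass gives $-[v]^2$ and $[u][v]$. Two two-coloured turns add $1$ to the first of these, and $1-[v]^2=[u][1-v]$.
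\item In line 5 with near colours $wb$, a pass and a turn give $[u]$. With near colours $bw$, a turn followed by a white crossing gives $[1-v]+\tau[v]=[u]$.
\item In line 6, a black cap and a two-coloured turn give $[u]$. The other black matching receives $-[v]$ from two turns and $[v]$ from a turn and a pass, so it cancels.
\end{itemize}
This completes the proof of Proposition~\ref{prop.local}. \qed

\subsection{The wall}

We prove Proposition~\ref{prop.wall}. The weights \eqref{eq.wallK} and \eqref{eq.wallchange} are invariant under reversing all orientations. It therefore suffices to treat an outward leg in (a), and, since $G^2=1$, a corner vertex with outward legs in (b).

\paragraph{Sliding past a leg}
We show that equality is exact when the obtuse crossing is not divided by $z$. One side is a reflection of type I followed by $X(1+a)$. The other is $X(1-a)$ followed by a reflection of type II. In $X(1+a)$ the black turn, the black cap, the pass and the all-white crossing weigh $-x,z,z,y$. In $X(1-a)$ they weigh $x,y,y,z$.

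The external data are the colours of the incoming strand, of the leg on the side of the lattice, and of the outgoing strand, together with the bonds $s_1$ before and $s_2$ after. Counting black as $1$ and white as $0$, both sides vanish unless $\text{in}+\text{leg}+s_1=\text{out}+1-s_2$. All remaining cases are listed below. Black ends that are not joined by an arc go to the wall.
\[
\begin{array}{ccc|cc}
\text{in, leg, out}&s_1s_2&\text{black arc}&\text{reflection first}&\text{crossing first}\\\hline
www&01&&yzP&yzP\\
www&10&&yN+cd&zQ\\
wwb&11&&gzd&gzd\\
bww&00&&gyd+gQ&gyd+gQ\\
wbw&00&&gz^2P&gyQ+gd\\
bwb&01&\text{in--out}&yzP&yzP\\
bwb&01&\text{none}&cxzd&cd-cy^2d\\
bwb&10&\text{in--out}&yz(P-cd)&yz(P-cd)\\
bwb&10&\text{none}&cyzd&cyzd\\
wbb&01&\text{leg--out}&zP&zP\\
wbb&01&\text{none}&0&cyd-cyd\\
wbb&10&\text{leg--out}&N-cxd&z(P-cd)\\
wbb&10&\text{none}&czd&czd\\
bbb&00&\text{leg--out}&gd-gxQ&gxz(P-cd)\\
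bbb&00&\text{in--leg}&gyzP&gyzP\\
bbb&00&\text{none}&gcxzd&gcxzd
\end{array}
\]
In every line the two entries agree, by \eqref{eq.xyz} and $P=1+cxy$.

\paragraph{The corner}
The arc $C$ is a reflection of type II on the bottom wall followed by one of type I on the right wall. It depends on the two bonds $(\sigma,\sigma')$ on the sides of these reflections away from the corner. The arc $\bar C$ is obtained from it by exchanging the walls, that is, by exchanging $\sigma$ with $\sigma'$ and primed with unprimed quantities. The corner weights \eqref{eq.corner} are invariant under this exchange.

When the two ends of the arc have different colours, $G$ is a pass of weight $1$. When they have the same colour, describe the arc by a triple $(t,f,w)$ as in \eqref{eq.wallK}. At $\tau=1$, the operator $G$ sends two ends on the wall to the same term, plus a white arc, minus a black arc. Together with Proposition~\ref{prop.local}(c), this gives
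\[
G(t,f,w)=(w,f,t).
\]
When two reflections are composed, each of $t$, $p=t-f$ and $w$ is multiplicative, apart from the terms with two changes of colour.

For the corner bonds $(0,0)$, the values of $C$ are
\[
\begin{array}{c|l}
\sigma\sigma'&C\\\hline
00&(t,f,w)=z\,\bigl(PQ',\ cxdP'+c'yd'P,\ P'Q\bigr)\\
10&b\to w\text{ with weight }gzdP'\\
01&b\to w\text{ with weight }g'zd'P\\
11&0
\end{array}
\]
For the other corner, with $F=cdP'+c'd'P-cc'dd'$, they are
\[
\begin{array}{c|l}
\sigma\sigma'&C\\\hline
00&w\to b\text{ with weight }gg'(Qd'+Q'd)\\
11&b\to w\text{ with weight }cdN'+c'd'N\\
01&(t,f,w)=g\,\bigl(xzPP',\ xzF,\ QN'+c'dd'\bigr)\\
10&(t,f,w)=g'\bigl(Q'N+cdd',\ yzF,\ yzPP'\bigr)
\end{array}
\]
In the last line we used $Q'N+cdd'-xzPP'=yzF$, which follows from $d'(1+c'xy)=y(x+z)P'$. In both tables, exchanging the walls has the same effect as exchanging $t$ and $w$. Hence $GC=\bar C$. \qed

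\section{Perspectives}\label{sec.persp}

Our proof is linear-algebraic and involves cancellations, so it does not give a bijection. It would be useful to have a combinatorial reading of the first-order term in $a$, comparable to the reading of the order zero by gyration.

We have not treated the ASM that are off-diagonally symmetric with respect to both diagonals, nor the alternative $L\times(L+1)/2$ domain proposed in \cite{mngb} for two open boundaries. Finally, for generic $\tau$ Theorem~\ref{thm.bw} constrains $\Phi$ but does not determine it. In particular it does not settle the conjectures of \cite{sp24,sp25} that relate the joint enumeration on U-turn domains to deformed Littlewood--Richardson coefficients.

\end{document}
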